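\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\hh}{\mathbb H}
\newcommand{\ac}{\mathcal A}
\newcommand{\bc}{\mathcal B}
\newcommand{\dc}{\mathcal D}
\newcommand{\ec}{\mathcal E}
\newcommand{\fc}{\mathcal F}
\newcommand{\ic}{\mathcal I}
\newcommand{\dd}{\mathbf d}
\newcommand{\x}{\mathbf x}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\Hnd}{\hh^{(k)}(n,d)}
\newcommand{\Hdd}{\hh^{(k)}(n,\dd)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

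\title{Sandwiching Regular Hypergraphs\\ in a Window of Optimal Order\thanks{MSC codes: 05C65, 05C80, 05C45.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge2$ and let $D=\binom{n-1}{k-1}$. We show that for $C^2\log n\le d\le D/2$ the random $d$-regular $k$-graph on $n$ vertices can be coupled with the random $k$-graph process so that, with probability tending to one, it lies between the two stages of the process with expected degrees $d\pm C\sqrt{d\log n}$. This is best possible up to the constant $C=C(k)$. For $k\ge3$ only the lower inclusion was known, with a larger error and for $d=o(D)$. For $k=2$ the result sharpens the theorem of Behague, Il'kovi\v c and Montgomery which settled the Kim--Vu sandwich conjecture. The proof covers nearly regular degree sequences and confirms a conjecture of Gao, Isaev and McKay about them. Its main tool is an entropy argument from communication complexity.
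\end{abstract}

\section{Introduction}

Let $k\ge2$ be fixed. We call every $k$-element subset of $[n]=\{1,\dots,n\}$ an \emph{edge}, and every set of edges a \emph{$k$-graph}. The largest possible degree of a vertex is
\[
D:=\binom{n-1}{k-1}.
\]
Let $\dd=(d_1,\dots,d_n)$ be an integer vector whose sum is divisible by $k$, and put
\[
d:=\frac1n\sum_v d_v,\qquad \hat d:=\min\{d,D-d\},\qquad r:=\max_v d_v-\min_v d_v,\qquad M:=\frac{nd}k .
\]
We always assume $0<d<D$. The vector $\dd$ is \emph{realizable} if it is the degree sequence of a $k$-graph, and then $\Hdd$ denotes a uniformly random $k$-graph with these degrees. For $r=0$ this is the \emph{regular} model $\Hnd$.

The other two models we need come from one \emph{random $k$-graph process}. Give the edges independent labels $\xi_e$, uniform on $[0,1]$. Then $\G(p):=\{e:\xi_e\le p\}$ is the \emph{binomial} random $k$-graph, and the $m$ edges with the smallest labels form the \emph{uniform} random $k$-graph $\G_m$.

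Throughout, $n$ is sufficiently large, logarithms are natural, and constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend on $k$ only. An event holds \emph{a.a.s.} if its probability tends to $1$ as $n\to\infty$.

Dudek, Frieze, Ruci\'nski and \v Sileikis \cite{DFRS1} showed that, for $k\ge3$ and $C\log n\le d=o(n^{1/2})$, one can have $\G_{\lfloor cM\rfloor}\subset\Hnd$ a.a.s., where $c>0$ is a small constant. Our main result traps $\Hdd$ from both sides in a short stretch of the process.

\begin{theorem}\label{thm:main}
For all $k\ge2$ and $a>0$ there is a constant $C$ such that the following holds for large $n$. If
\[
w:=C\Bigl(r+\sqrt{\hat d\log n}\Bigr)\le\hat d,
\]
then $\dd$ is realizable, and $\Hdd$ can be coupled with the labels $(\xi_e)$ so that, with probability at least $1-n^{-a}$,
\[
\G\Bigl(\frac{d-w}D\Bigr)\subset\Hdd\subset\G\Bigl(\frac{d+w}D\Bigr).
\]
\end{theorem}

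\noindent The order of $w$ cannot be reduced (see Remark~\ref{rem:opt}). We record two consequences. The first is in the form used in \cite{DFRS1}, and the second is the usual asymptotic form of a sandwich theorem.

\begin{corollary}\label{cor:m}
For every $k\ge2$ there is a constant $C'$ such that, if $d\le D/2$ and $\gamma:=C'\sqrt{(\log n)/d}\le1$, then under a suitable coupling
\[
\G_{\lfloor(1-\gamma)M\rfloor}\subset\Hnd\subset\G_{\lceil(1+\gamma)M\rceil}\qquad\text{a.a.s.}
\]
\end{corollary}

\begin{corollary}\label{cor:KV}
Let $k\ge2$ and let $\dd$ be realizable, with $\log n=o(d)$ and $r=o(\hat d)$. Then there are $p_-,p_+=(1+o(1))d/D$ and a coupling under which
\[
\G(p_-)\subset\Hdd\subset\G(p_+)\qquad\text{a.a.s.}
\]
\end{corollary}

For $k\ge3$, the strongest earlier result we know is again due to Dudek, Frieze, Ruci\'nski and \v Sileikis \cite{DFRS2}. It gives the lower inclusion in Corollary~\ref{cor:m} when $\gamma$ is at least a large multiple of $(d/n^{k-1}+(\log n)/d)^{1/3}+1/n$. We know of no earlier upper inclusion with asymptotically matching density.

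For regular graphs, Corollary~\ref{cor:KV} is the sandwich conjecture of Kim and Vu \cite{KV}. After work of Gao, Isaev and McKay \cite{GIM1,GIM2} and of Klimo\v sov\'a, Reiher, Ruci\'nski and \v Sileikis \cite{KRRS}, it was proved by Behague, Il'kovi\v c and Montgomery \cite{BIM}; see also \cite{GIP}. Their theorem has $w=\eps d$ for fixed $\eps>0$ and $d\ge C(\eps)\log n$, and they ask how small the error can be. The optimal order had been reached in \cite{KRRS} for one of the two inclusions, in part of the range of densities. That paper treats bipartite graphs and outlines an adaptation to non-bipartite ones. For graphs with $r=o(\hat d)$, Corollary~\ref{cor:KV} was conjectured in \cite{GIM1}. It was known when $\hat d=\Omega(n)$ \cite{GIM1}, and when $\log^4n=o(\hat d)$ and $r=o(\hat d/\log n)$ \cite{GIM2}.

Here is the plan of the proof. We color an edge red if it belongs to $\Hdd$ and blue otherwise. In Section~\ref{sec:prelim} we hide the colors of a random set of edges, about $h$ of each color at each vertex. In Section~\ref{sec:move} we show that what remains visible says almost nothing about whether one unit of degree has been moved from one vertex to another. In Section~\ref{sec:guess} we deduce that, given the visible colors, every hidden edge is red with probability close to $1/2$. In Section~\ref{sec:embed} we uncover the colors in rounds, halving $h$ each time, and let the labels $\xi_e$ decide the outcomes. This gives Theorem~\ref{thm:main}. Three auxiliary propositions are proved in Section~\ref{sec:rest}.

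Several ingredients have precedents. Couplings driven by conditional edge probabilities are used in \cite{DFRS2,GIM1,GIM2,KRRS,BIM}. Comparing degree sequences that differ by one unit is central to the work of Liebenau and Wormald \cite{LW}. Exchanging a given vertex with a typical vertex of high entropy goes back to Johansson, Kahn and Vu \cite{JKV}. Proposition~\ref{prop:rect} is a variant of Razborov's lemma on set disjointness \cite{R}, in the sharp form of Braun, Fiorini, Pokutta and Steurer \cite{BFPS}, and its proof follows the information-theoretic approach of \cite{BJKS,BM}. The main new step is the reduction of edge probabilities to that lemma. It replaces the long switchings of \cite{GIM2,BIM}.

Corollary~\ref{cor:KV} transfers both sides of a sharp threshold. For example, a \emph{tight Hamilton cycle} consists of all sets of $k$ consecutive vertices in some cyclic ordering of $[n]$.

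\begin{theorem}[\cite{DF}]\label{thm:DF}
Fix $k\ge4$ and $\delta>0$. A.a.s.\ $\G(p)$ has a tight Hamilton cycle if $p\ge(1+\delta)\e/n$, and has none if $p\le(1-\delta)\e/n$.
\end{theorem}

\noindent Combining this with Corollary~\ref{cor:KV} gives the following.

\begin{corollary}
Fix $k\ge4$ and $\delta>0$, and let $\dd$ be as in Corollary~\ref{cor:KV}. A.a.s.\ $\Hdd$ has a tight Hamilton cycle if $d\ge(1+\delta)\e D/n$, and has none if $d\le(1-\delta)\e D/n$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

Taking complements and replacing $\xi_e$ by $1-\xi_e$, we may assume in the proof of Theorem~\ref{thm:main} that $d\le D/2$. Set
\[
p:=d/D,\qquad L:=\log n+r^2/d .
\]
The hypothesis of the theorem gives
\begin{equation}\label{eq:L}
C\sqrt{dL}\le w,\qquad d\ge C^2L,\qquad r+1\le2\sqrt{dL}.
\end{equation}
The constants $C_1,C_2,C_3\ge1$ below do not depend on $C$, which is chosen last. Let $\dc$ be the set of integer vectors $\x$ with sum $nd$ and $|x_v-d|\le r+1$ for all $v$. We write $\one_v$ and $\one_e$ for the indicator vectors of a vertex and of an edge, and $S+v$ for $S\cup\{v\}$.

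Let $0<h\le d/2$. Under the measure $Q=Q_h$, the edges receive independent \emph{states} $\omega_e\in\{0,1,\bar0,\bar1\}$ with probabilities
\[
q_0=\frac{D-d-h}D,\qquad q_1=\frac{d-h}D,\qquad q_{\bar0}=q_{\bar1}=\frac hD .
\]
All four are at least $h/D$, and $q_0\ge1/4$. An edge is \emph{red} if its state is $1$ or $\bar1$, and \emph{blue} otherwise. It is \emph{hidden} if its state has a bar. The \emph{observation} $O$ is obtained from $\omega$ by replacing both barred states with the symbol $*$. Let $\deg$ be the degree sequence of the red $k$-graph, and let
\[
\zeta(\x):=Q(\deg=\x).
\]
The red $k$-graph is distributed as $\G(p)$, so $\zeta$ does not depend on $h$. Conditionally on $\deg=\x$ it is distributed as $\hh^{(k)}(n,\x)$. Given the colors, the edges are hidden independently, red ones with probability $h/d$ and blue ones with probability $h/(D-d)$.

We will use the following resampling, a hypergraph form of the ``curveball trade'' \cite{S}. Fix distinct vertices $u,v$. A \emph{pair} consists of the edges $S+u$ and $S+v$, where $S$ is a $(k-1)$-set avoiding $u$ and $v$. It is \emph{mixed} if its edges have different colors. Let $b=b(u,v)$ be the number of mixed pairs, and $b_u$ the number of those whose red edge contains $u$. To \emph{trade $u$ and $v$} is to condition on the states of all edges lying in no pair, and on the unordered couple of states in each pair. What remains random is the orientation of each pair with two different states. Under $Q$ these orientations are independent and uniform. They affect neither $\deg(u)+\deg(v)$ nor the degrees of the other vertices, and
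\begin{equation}\label{eq:trade}
\deg(u)-\deg(v)=2b_u-b .
\end{equation}
Call an integer vector with sum $nd$ \emph{balanced} if its entries differ by at most $1$.

\begin{proposition}\label{prop:bal}
If $\x$ is balanced, then $\zeta(\x)\ge n^{-kn}$.
\end{proposition}

\begin{proof}
Let $\mathbf y$ be an integer vector with $y_u\ge y_v+2$, and trade $u$ and $v$. If $\deg=\mathbf y$ is still possible, then by \eqref{eq:trade} it is equivalent to $b_u=j$ for some $j\ge b/2+1$, and $\deg=\mathbf y-\one_u+\one_v$ is equivalent to $b_u=j-1$. Since $\binom b{j-1}\ge\binom bj$, we get $\zeta(\mathbf y-\one_u+\one_v)\ge\zeta(\mathbf y)$. So the balanced vectors, which are permutations of one another, maximize $\zeta$ among vectors with sum $nd$.

There are at most $(D+1)^n\le n^{(k-1)n}$ degree sequences. The sum equals $nd$ with probability at least $(\binom nk+1)^{-1}\ge n^{-n}$, because $M$ is the mode of $\Bi(\binom nk,p)$.
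\end{proof}

Besides Chernoff's bounds \cite[Chapter 2]{JLR}, we use Hoeffding's inequality \cite{H}: if $X$ is binomial or hypergeometric with $s$ trials, then
\begin{equation}\label{eq:hoef}
\Prob(|X-\E X|\ge y)\le2\e^{-2y^2/s},\qquad y\ge0 .
\end{equation}

Finally, we recall some properties of relative entropy (see \cite{CT}). Let $\mu$ and $\nu$ be probability measures on a finite set, with $\mu$ absolutely continuous with respect to $\nu$. For random variables $X,Y$ put
\[
\KL(X):=\sum_x\mu(X=x)\log\frac{\mu(X=x)}{\nu(X=x)},\qquad \KL(X\mid Y):=\KL(X,Y)-\KL(Y).
\]
Thus $\KL(X\mid Y)$ is the $\mu$-average of the relative entropy between the two conditional laws of $X$ given $Y$.
\begin{itemize}
\item[(E1)] If $X$ determines $Y$, then $0\le\KL(Y)\le\KL(X)$. If $\mu=\nu(\cdot\mid\ec)$, then $\KL(X)\le\log(1/\nu(\ec))$.
\item[(E2)] If $X$ and $Z$ are conditionally independent given $Y$ under $\nu$, then $\KL(X\mid Y)\le\KL(X\mid Y,Z)$.
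\item[(E3)] If the variables $X_e$, $e\in E$, are conditionally independent given $Y$ under $\nu$, and each $e$ lies in at most $k$ of the sets $E_v\subset E$, then
\[
\sum_v\KL\bigl((X_e)_{e\in E_v}\mid Y\bigr)\le k\KL\bigl((X_e)_{e\in E}\mid Y\bigr).
\]
\item[(E4)] The $\mu$-average of the $\ell_1$-distance between the two conditional laws of $X$ given $Y$ is at most $\sqrt{2\KL(X\mid Y)}$.
\item[(E5)] If an event $\bc$ is determined by $(X,Y)$ and $\nu(\bc\mid Y)\le\e^{-y}$ always, where $y>0$, then $\mu(\bc)\le(\KL(X\mid Y)+1)/y$.
\end{itemize}
In (E2) the difference of the two sides is a conditional mutual information under $\mu$. Shearer's inequality (E3) follows by expanding both sides along a fixed order of $E$ and applying (E2). Item (E4) is Pinsker's inequality combined with Jensen's. Item (E5) follows by applying (E1), given $Y$, to the indicator of $\bc$.

\section{Moving one unit of degree}\label{sec:move}

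The following lemma is the core of the paper. We prove it here, apart from two propositions whose proofs are postponed to Section~\ref{sec:rest}.

\begin{lemma}\label{lem:move}
There is a constant $C_1=C_1(k)$ with the following property. Let $0<h\le d/2$, $\Lambda\ge L$ and $\x\in\dc$, and let $\ac$ be a set of observations. Suppose that
\[
\zeta(\x)\ge\e^{-n\Lambda}\qquad\text{and}\qquad Q(O\in\ac\mid\deg=\x)\ge\e^{-\Lambda}.
\]
Then for all distinct vertices $u_1,u_2$,
\[
Q(O\in\ac,\ \deg=\x-\one_{u_1}+\one_{u_2})\ge\Bigl(1-C_1\sqrt{\Lambda/h}\Bigr)\,Q(O\in\ac,\ \deg=\x).
\]
\end{lemma}

We reduce the lemma to a statement about product functions. Let $I$ be a finite set whose elements have \emph{positions} $\sigma\in\{1,2,3\}^I$ and \emph{colors} $\chi\in\{0,1\}^I$. The \emph{table} of $(\sigma,\chi)$ is $\bt=(t_{jc})$, where $t_{jc}$ counts the elements with position $j$ and color $c$. Let $\Omega_\bt$ be the set of all $(\sigma,\chi)$ with table $\bt$, and let $\langle\cdot\rangle_\bt$ denote the average over $\Omega_\bt$. Let $\bt'$ be obtained from $\bt$ by decreasing $t_{11}$ and $t_{20}$ by one and increasing $t_{10}$ and $t_{21}$ by one. Then
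\begin{equation}\label{eq:ratio}
\frac{|\Omega_{\bt'}|}{|\Omega_\bt|}=\frac{t_{11}\,t_{20}}{(t_{21}+1)(t_{10}+1)} .
\end{equation}
Let $V$ consist of $\sigma$ and the colors of the elements in positions $1$ and $2$.

\begin{proposition}\label{prop:rect}
Suppose that all entries of $\bt$ are at least $m$, a positive integer. Let $f=f(\sigma)$ and $g=g(\chi)$ be nonnegative functions with $\langle fg\rangle_\bt>0$. Let $\mu$ be the probability measure on $\Omega_\bt$ proportional to $fg$, let $\nu$ be the uniform one, and put $\kappa_1:=\KL(\sigma\mid\chi)$ and $\kappa_2:=\KL(\chi\mid V)$. Then
\[
\langle fg\rangle_{\bt'}\ge\Bigl(1-6\sqrt{(\kappa_1+\kappa_2)/m}\Bigr)\langle fg\rangle_\bt .
\]
\end{proposition}

\noindent Note that $\kappa_2$ concerns only the colors in position $3$. This is why $u_1$ and $u_2$ may be arbitrary: only a third vertex, which we choose, has to be typical.

We now set up the proof of Lemma~\ref{lem:move}. Put $\eps:=\sqrt{\Lambda/h}$ and
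\[
\ec:=\{O\in\ac,\ \deg=\x\},\qquad \ec':=\{O\in\ac,\ \deg=\x-\one_{u_1}+\one_{u_2}\}.
\]
It suffices to show that $Q(\ec')\ge(1-O(\eps))Q(\ec)$ when $\eps$ is below a small constant depending on $k$. For larger $\eps$ the lemma is trivial once $C_1$ is large. Let
\[
P:=Q(\cdot\mid\deg=\x),\qquad P^*:=Q(\cdot\mid\ec),
\]
and write $\KL_Q$ and $\KL_P$ for relative entropies of $P^*$ with respect to $Q$ and $P$. By (E1),
\begin{equation}\label{eq:total}
\KL_Q(\omega)\le(n+1)\Lambda,\qquad \KL_P(\omega)\le\Lambda .
\end{equation}
Let $W$ list the states of the edges meeting $\{u_1,u_2\}$. For $v\ne u_1,u_2$, let $\omega^v$ list the states of the other edges containing $v$. Under $Q$, the edges avoiding $u_1,u_2$ have independent states given $W$, and also given $(W,O)$. So (E3) yields
\[
\sum_{v\ne u_1,u_2}\bigl(\KL_Q(\omega^v\mid W)+\KL_Q(\omega^v\mid W,O)\bigr)\le2k(n+1)\Lambda ,
\]
and we can fix a third vertex $u_3$ with
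\begin{equation}\label{eq:u3}
\KL_Q(\omega^{u_3}\mid W)+\KL_Q(\omega^{u_3}\mid W,O)\le3k\Lambda .
\end{equation}

Let $U:=\{u_1,u_2,u_3\}$. A \emph{stem} is a $(k-1)$-set $S$ disjoint from $U$, and its \emph{pattern} is $(\omega_{S+u_1},\omega_{S+u_2},\omega_{S+u_3})$. A stem is \emph{active} if one of these three edges is hidden and the other two have state $0$. Let $I$ be the set of active stems. For $S\in I$ with hidden edge $S+u_j$, put $\sigma_S:=j$, and put $\chi_S:=1$ if this edge is red and $\chi_S:=0$ otherwise. Let $\bt$ be the table of $(\sigma,\chi)$.

\begin{proposition}\label{prop:table}
With $P^*$-probability $1-O(\eps)$, for both $c=0$ and $c=1$,
\begin{equation}\label{eq:good}
t_{3c}\ge h/400,\qquad t_{1c}=(1+O(\eps))t_{3c},\qquad t_{2c}=(1+O(\eps))t_{3c}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
Let $\Phi$ consist of the set $I$, the observation on the edges disjoint from $U$, and the states of all edges meeting $U$ other than the edges $S+u_j$ with $S\in I$. Let $Y$ list the colors of the hidden edges disjoint from $U$. Then $(\Phi,\sigma,\chi,Y)$ determines $\omega$. Under $Q$, given $\Phi$, the variables $\sigma,\chi,Y$ are independent and uniform. Moreover, once $\Phi$ is fixed,
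\begin{itemize}
\item the observation $O$ is a function of $\sigma$;
\item the degrees outside $U$ are functions of $(\chi,Y)$, since an active stem $S$ contributes $\chi_S$ to the degree of each of its vertices whatever $\sigma_S$ is;
\item $\deg(u_j)-t_{j1}$ is constant, for $j=1,2,3$.
\end{itemize}
Let $f(\sigma)$ be the indicator of $O\in\ac$. Let $g(\chi)$ be the $Q$-probability, given $\Phi$ and $\chi$, that all degrees outside $U$ agree with $\x$.

Consider a value of $(\Phi,\bt)$ which has positive $P^*$-probability and satisfies \eqref{eq:good}. With this $\Phi$, the table $\bt$ gives the degrees on $U$ required by $\ec$, and hence $\bt'$ gives those required by $\ec'$. Therefore
\begin{align*}
Q(\ec,\text{ table }\bt\mid\Phi)&=6^{-|I|}\,|\Omega_\bt|\,\langle fg\rangle_\bt,\\
Q(\ec',\text{ table }\bt'\mid\Phi)&=6^{-|I|}\,|\Omega_{\bt'}|\,\langle fg\rangle_{\bt'} .
\end{align*}
By \eqref{eq:ratio}, \eqref{eq:good} and Proposition~\ref{prop:rect} with $m=\lceil h/500\rceil$, the second quantity is at least $1-O(\eps+\sqrt{(\kappa_1+\kappa_2)/h})$ times the first. Here $\kappa_1$ and $\kappa_2$ depend on $(\Phi,\bt)$. The map $\bt\mapsto\bt'$ is injective. Summing over $(\Phi,\bt)$ and using Proposition~\ref{prop:table} and Jensen's inequality, we get
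\begin{equation}\label{eq:sum}
\frac{Q(\ec')}{Q(\ec)}\ge1-O(\eps)-O\Bigl(\sqrt{\E^*(\kappa_1+\kappa_2)/h}\Bigr),
\end{equation}
where $\E^*$ is the expectation under $P^*$.

Given $(\Phi,\bt)$, the law of $(\sigma,\chi)$ on $\Omega_\bt$ is uniform under $Q$, proportional to $g$ under $P$, and proportional to $fg$ under $P^*$. In particular, the law of $\sigma$ given $(\Phi,\bt,\chi)$ is the same under $P$ as under $Q$. So \eqref{eq:total} gives
\[
\E^*\kappa_1=\KL_P(\sigma\mid\Phi,\bt,\chi)\le\Lambda .
\]
Next, $(W,O,\omega^{u_3})$ determines $(\Phi,\sigma,\chi)$, while $(\Phi,V)$ determines $(W,O)$. By (E1) and \eqref{eq:u3},
\begin{align*}
\E^*\kappa_2&=\KL_Q(\Phi,\sigma,\chi)-\KL_Q(\Phi,\bt,V)\\
&\le\KL_Q(W,O,\omega^{u_3})-\KL_Q(W,O)\le3k\Lambda .
\end{align*}
Thus the right-hand side of \eqref{eq:sum} is $1-O(\eps)$.
\end{proof}

\section{Guessing the color of a hidden edge}\label{sec:guess}

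Call a change $\x\mapsto\x-\one_u+\one_v$ a \emph{move}. We first use Lemma~\ref{lem:move} to verify its own hypothesis on $\zeta$.

\begin{proposition}\label{prop:zeta}
There is a constant $C_2=C_2(k)$ such that $\zeta(\x)\ge\e^{-C_2nL}$ for all $\x\in\dc$. In particular, $\dd$ is realizable.
\end{proposition}

\begin{proof}
Choose $C_2$ with $C_2\ge k+6C_1\sqrt{C_2}$. Start from a balanced vector and repeatedly move a unit from a coordinate above its value in $\x$ to a coordinate below its value in $\x$. We stay in $\dc$ and reach $\x$ after at most $n(r+1)\le2n\sqrt{dL}$ moves. Initially $\zeta\ge\e^{-knL}$, by Proposition~\ref{prop:bal}.

As long as $\zeta\ge\e^{-C_2nL}$, Lemma~\ref{lem:move} applies with $h=d/2$, $\Lambda=C_2L$ and $\ac$ the set of all observations. Since $d\ge C^2L$ with $C$ large, the next move multiplies $\zeta$ by at least
\[
1-C_1\sqrt{2C_2L/d}\ge\exp\bigl(-3C_1\sqrt{C_2L/d}\bigr).
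\]
By induction, $\zeta\ge\exp(-knL-6C_1\sqrt{C_2}\,nL)\ge\e^{-C_2nL}$ along the whole path.
\end{proof}

Let $\Prob_h:=Q_h(\cdot\mid\deg=\dd)$. For an observation $o$ of positive probability define
\[
\pi_e(o):=\Prob_h(e\text{ is red}\mid O=o).
\]

\begin{lemma}\label{lem:guess}
For every $a'>0$ there is a constant $C_3=C_3(k,a')$ such that the following holds for $0<h\le d/2$. With $\Prob_h$-probability at least $1-n^{-a'}$, every hidden edge $e$ satisfies
\[
\bigl|\pi_e(O)-\tfrac12\bigr|\le C_3\sqrt{L/h}.
\]
\end{lemma}

\begin{proof}
Put $\Lambda:=\max\{C_2,\,a'+3k+2\}L$, $\eps:=\sqrt{\Lambda/h}$ and $\eta:=kC_1\eps$. Note that $\eta\ge n^{-k}$. We prove the bound $2\eta$, so we may assume $\eta\le1/2$.

Fix distinct edges $e,e'$. Let $\bc$ be the set of observations $o$ of positive probability with $o_e=o_{e'}=*$ and $\pi_e(o)-\pi_{e'}(o)>\eta$. We claim that
\begin{equation}\label{eq:pair}
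\Prob_h(O\in\bc)<n^{-a'-2k-1}.
\end{equation}
Suppose not, and let
\[
y:=\Prob_h(O\in\bc,\ \omega_e=\bar1,\ \omega_{e'}=\bar0),\qquad y':=\Prob_h(O\in\bc,\ \omega_e=\bar0,\ \omega_{e'}=\bar1).
\]
The definition of $\bc$ gives
\begin{equation}\label{eq:yy}
y-y'>\eta\,\Prob_h(O\in\bc)\ge\eta y ,
\end{equation}
and in particular $y\ge n^{-a'-3k-1}$.

Let $\ac$ be obtained from $\bc$ by changing, in every observation, the entry at $e$ to $1$ and the entry at $e'$ to $0$. Put $\psi(\x):=Q(O\in\ac,\ \deg=\x)$. As $Q$ is a product measure,
\[
y=\rho\,\frac{\psi(\dd)}{\zeta(\dd)},\qquad y'=\rho\,\frac{\psi(\dd+\one_e-\one_{e'})}{\zeta(\dd)},\qquad\text{where }\rho:=\frac{q_{\bar0}q_{\bar1}}{q_0q_1}\le1 .
\]
Join $\x_0=\dd$ to $\x_\ell=\dd+\one_e-\one_{e'}$ by $\ell\le k$ moves inside $\dc$. Applying Lemma~\ref{lem:move} to the set of all observations along the reversed path, we get $\zeta(\dd)\ge(1-C_1\eps)^k\zeta(\x_i)\ge\zeta(\x_i)/2$ for every $i$.

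We show by induction that $\psi(\x_i)\ge(1-C_1\eps)^i\psi(\dd)$. If this holds for some $i<\ell$, then
\[
\frac{\psi(\x_i)}{\zeta(\x_i)}\ge\frac{\psi(\dd)}{4\zeta(\dd)}\ge\frac y4\ge\e^{-\Lambda},
\]
so Lemma~\ref{lem:move} applies to $\ac$ and $\x_i$ and gives the bound for $i+1$. For $i=\ell$ we obtain $y'\ge(1-\eta)y$, contradicting \eqref{eq:yy}. This proves \eqref{eq:pair}.

By the union bound, with probability at least $1-n^{-a'-1}$ the values $\pi_e(O)$ of any two hidden edges differ by at most $\eta$. Let $X_1$ and $X_0$ be the numbers of hidden red and hidden blue edges. Both are determined by $O$, since there are exactly $M$ red edges. So the average of $\pi_e(O)$ over the hidden edges is $X_1/(X_0+X_1)$. Both variables are binomial with mean $nh/k$. By Chernoff's bound, with probability at least $1-4\e^{-n\Lambda/(3k)}$ both differ from this mean by at most $\eps nh/k$. Then the average is within $\eps\le\eta$ of $1/2$, and the lemma follows.
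\end{proof}

\section{Embedding $\Hdd$ into the process}\label{sec:embed}

We first describe a coupling which makes sense for every realizable $\dd$. Let $H=\Hdd$ be the red $k$-graph, and start with all edges hidden, that is, $O^0_e=*$ for all $e$. In round $j=1,\dots,J$, each hidden edge independently stays hidden with probability $\alpha_j$ if it is red and $\beta_j$ if it is blue. Otherwise its color is revealed. Let $O^j$ be the observation after round $j$.

Fix an order of the edges, and order the pairs $(j,e)$ lexicographically. Let $\fc_{j,e}$ list the values $O^i_f$ with $(i,f)<(j,e)$, and put
\[
\theta=\theta_{j,e}:=\Prob(e\in H\mid\fc_{j,e}).
\]
If $O^{j-1}_e=*$, then given $\fc_{j,e}$ the entry $O^j_e$ equals $1$, $*$, $0$ with respective probabilities
\begin{equation}\label{eq:three}
\theta(1-\alpha_j),\qquad\theta\alpha_j+(1-\theta)\beta_j,\qquad(1-\theta)(1-\beta_j).
\end{equation}

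We now generate the same variables from the labels, by subdividing intervals as in \cite{HH}. Put $\ic^0_e:=[0,1]$ and go through the pairs $(j,e)$ in order. If $e$ is already revealed, put $O^j_e:=O^{j-1}_e$. Otherwise cut $\ic^{j-1}_e$ into a left, a middle and a right interval in the proportions \eqref{eq:three}, and call the middle one $\ic^j_e$. Let $O^j_e$ be $1$, $*$ or $0$ according as $\xi_e$ lies in the left, middle or right interval.

The label vectors which produce a given history form a box. So, given the history, the label of an edge that is still hidden is uniform on its current interval. By induction, $(O^1,\dots,O^J)$ has the correct law. Finally, draw $H$ from its conditional law given $(O^1,\dots,O^J)$. Then $H$ is distributed exactly as $\Hdd$ and agrees with all revealed colors.

For Theorem~\ref{thm:main}, put $h_j:=d/2^j$ and let $J$ be the largest integer with $h_J\ge\sqrt{dL}$. Then $1\le J\le n$. Take
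\[
\alpha_1=\frac12,\qquad\beta_1=\frac p{2(1-p)},\qquad\alpha_j=\beta_j=\frac12\quad(j\ge2).
\]
With this choice $(H,O^j)$ has the law given by $\Prob_{h_j}$. Let $C_3$ be the constant of Lemma~\ref{lem:guess} for $a':=a+3k+1$, and put $\eta_j:=C_3\sqrt{L/h_j}$. By \eqref{eq:L}, for large $C$ and all $j\le J$,
\[
n^{-k}\le p\eta_1\le\eta_j\le C_3/\sqrt C\le1/10 .
\]

\begin{proposition}\label{prop:theta}
With probability at least $1-n^{-a}$, every edge $e$ satisfies $|\theta_{1,e}-p|\le6p\eta_1$, and also $|\theta_{j,e}-\frac12|\le2\eta_j$ whenever $2\le j\le J$ and $O^{j-1}_e=*$.
\end{proposition}

\begin{proof}
Fix $(j,e)$. Let $\tilde O$ be $O^j$ with its entry at $e$ overwritten by $*$. Given $H$ and $\tilde O$, the edge $e$ is hidden in $O^j$ with probability at least $h_j/D\ge n^{-k}$. Hence $\Prob(\tilde O=o)\le n^k\,\Prob(O^j=o)$ for all $o$ with $o_e=*$. Thus $\pi:=\pi_e(\tilde O)$, computed for $h=h_j$, is well defined. By Lemma~\ref{lem:guess}, the event $\bc:=\{|\pi-\frac12|>\eta_j\}$ has probability at most $n^{k-a'}$. By Markov's inequality, with probability at least $1-n^{2k-a'}$,
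\begin{equation}\label{eq:markov}
\Prob(\bc\mid\fc_{j,e})\le n^{-k}.
\end{equation}

Let $\fc^+:=(O^0,\dots,O^{j-1},\tilde O)$ and $\theta^+:=\Prob(e\in H\mid\fc^+)$. Since $\fc^+$ determines $\fc_{j,e}$, we have $\theta_{j,e}=\E(\theta^+\mid\fc_{j,e})$. Fix a value of $\fc^+$ with $O^{j-1}_e=*$ and $\tilde O=o$. We compare its likelihood, as a function of $H$, with that of the event $O^j=o$. Both are products over the edges. For each edge other than $e$ the two factors are proportional. For $j\ge2$ this is true for $e$ as well, because $\alpha_j=\beta_j$, and so $\theta^+=\pi$. For $j=1$ the factor of $e$ in the first likelihood is $1$. In the second it is $h_1/d$ if $e\in H$ and $h_1/(D-d)$ otherwise. So in this case
\[
\theta^+=\frac{p\pi}{p\pi+(1-p)(1-\pi)} .
\]
Outside $\bc$ we therefore have $|\theta^+-\frac12|\le\eta_j$ if $j\ge2$, and $|\theta^+-p|\le5p\eta_1$ if $j=1$. Together with \eqref{eq:markov}, this gives the required bound on $\theta_{j,e}$. It remains to take a union bound over at most $n^{k+1}$ pairs $(j,e)$.
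\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Realizability was shown in Proposition~\ref{prop:zeta}. Use the coupling above, assume the conclusion of Proposition~\ref{prop:theta}, and fix an edge $e$. Let $c_j$ be the midpoint of $\ic^j_e$, whenever this interval is defined. With $\theta=\theta_{1,e}$ we have
\[
\ic^1_e=\bigl[\theta/2,\ \theta+(1-\theta)\beta_1\bigr].
\]
This is $[p/2,3p/2]$ for $\theta=p$, and both its midpoint and its length are $1$-Lipschitz in $\theta$. So $|c_1-p|\le6p\eta_1=12\eta_1h_1/D$ and $|\ic^1_e|\le2p$. For $j\ge2$, \eqref{eq:three} gives
\[
|\ic^j_e|=\tfrac12|\ic^{j-1}_e|\le4h_j/D,\qquad c_j-c_{j-1}=\bigl(\theta_{j,e}-\tfrac12\bigr)|\ic^j_e| .
\]
Consequently every midpoint $c_j$, $j\ge1$, satisfies
\[
|c_j-p|\le\frac{12}D\sum_{i=1}^J\eta_ih_i\le\frac{12C_3\sqrt{dL}}D\sum_{i\ge1}2^{-i/2}\le\frac{30C_3\sqrt{dL}}D .
\]
If $e$ is revealed to be red in round $j$, then $\xi_e\le c_j$. If it is revealed to be blue in round $j$, then $\xi_e\ge c_j$. If it is never revealed, then $|\xi_e-c_J|\le2h_J/D\le4\sqrt{dL}/D$. Take $C>30C_3+4$. By \eqref{eq:L}, every $e\in H$ then has $\xi_e<p+w/D$, and every $e\notin H$ has $\xi_e>p-w/D$. These are the two inclusions.
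\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:m}]
Apply Theorem~\ref{thm:main} with $a=1$ and put $C':=2C$, so that $w=\gamma d/2$. The sizes of $\G((d\pm w)/D)$ have means $(1\pm\gamma/2)M$ and variances at most $2M$. Since $\gamma^2M\to\infty$, a.a.s.\ both sizes lie between $(1-\gamma)M$ and $(1+\gamma)M$.
\end{proof}

Corollary~\ref{cor:KV} includes the range $D-d=O(\log n)$, which Theorem~\ref{thm:main} does not cover. There a crude bound is enough.

\begin{proposition}\label{prop:sparse}
If $\x$ is realizable and $1\le x_v\le\log^2n$ for all $v$, then there is a coupling under which $\hh^{(k)}(n,\x)\subset\G(2/\log n)$ a.a.s.
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:KV}]
Let $C$ correspond to $a=1$. If $\hat d\ge4C^2\log n$, then $w\le\hat d$ and $w=o(d)$, so Theorem~\ref{thm:main} applies. Otherwise $\hat d=D-d=O(\log n)$ and $d/D=1-o(1)$. As $r=o(\hat d)$, all the integers $D-d_v$ lie between $1$ and $\log^2n$. Apply Proposition~\ref{prop:sparse} to the complement of $\Hdd$ and the labels $1-\xi_e$. This gives the claim with $p_-=1-2/\log n$ and $p_+=1$.
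\end{proof}

\section{Remaining proofs}\label{sec:rest}

\begin{proof}[Proof of Proposition~\ref{prop:rect}]
Normalize so that $\langle fg\rangle_\bt=1$. We build $(\sigma,\chi)$ from an ordering $\Gamma$ of $I$ and two vectors $A,B\in\{0,1\}^m$. Split the first $4m$ elements of $\Gamma$ into $m$ consecutive quadruples. The $i$th quadruple receives
\[
\text{colors }\begin{cases}(1,0,1,0)&\text{if }A_i=0,\\(0,1,1,0)&\text{if }A_i=1,\end{cases}\qquad
\text{positions }\begin{cases}(3,3,1,2)&\text{if }B_i=0,\\(1,2,3,3)&\text{if }B_i=1.\end{cases}
\]
If $(A_i,B_i)\ne(1,1)$, the quadruple contributes one to each of $t_{11},t_{20},t_{30},t_{31}$. If $(A_i,B_i)=(1,1)$, it contributes one to each of $t_{10},t_{21},t_{30},t_{31}$. The remaining elements receive positions and colors, in the order $\Gamma$, from a fixed list, chosen so that the table is $\bt$ when $A=B=0$.

Thus $\chi$ is a function of $(\Gamma,A)$ and $\sigma$ is a function of $(\Gamma,B)$. Fix $A,B$ and let $\Gamma$ be uniformly random. Then $(\sigma,\chi)$ is uniform on $\Omega_\bt$ if no pair $(A_i,B_i)$ equals $(1,1)$, and uniform on $\Omega_{\bt'}$ if exactly one does.

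Extend $\nu$ to a law of $(\Gamma,A,B)$ by taking $\Gamma$ uniform and the pairs $(A_i,B_i)$ uniform on $\{(0,0),(0,1),(1,0)\}$, all independently. Extend $\mu$ by giving it density $fg$ with respect to $\nu$. This density depends only on $(\sigma,\chi)$, so $\KL(\Gamma,A,B)=\KL(\sigma,\chi)$. The pair $(\Gamma,A)$ determines $\chi$. The pair $(\Gamma,B)$ determines $V$, because in every quadruple the element in position $1$ has color $1$ and the element in position $2$ has color $0$. By (E1),
\[
\KL(B\mid\Gamma,A)\le\kappa_1,\qquad\KL(A\mid\Gamma,B)\le\kappa_2 .
\]
Let $Z_i:=(\Gamma,A_{<i},B_{>i})$. By (E2),
\begin{align*}
\delta_i&:=\KL(A_i\mid Z_i,B_i)\le\KL(A_i\mid\Gamma,B,A_{<i}),\\
\delta_i'&:=\KL(B_i\mid Z_i,A_i)\le\KL(B_i\mid\Gamma,A,B_{>i}).
\end{align*}
Summed over $i$, the right-hand sides give $\KL(A\mid\Gamma,B)$ and $\KL(B\mid\Gamma,A)$. So we can fix $i$ with $\delta_i+\delta_i'\le(\kappa_1+\kappa_2)/m$.

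For $\alpha,\beta\in\{0,1\}$, overwrite $(A_i,B_i)$ by $(\alpha,\beta)$, and let $F_{\alpha\beta}$ be the conditional $\nu$-expectation of the resulting value of $fg$, given $Z_i$. Then
\[
\E_\nu F_{00}=1,\qquad\E_\nu F_{11}=\langle fg\rangle_{\bt'} .
\]
Given $Z_i$, the resulting $\sigma$ depends only on $\beta$ and $B_{<i}$, and the resulting $\chi$ only on $\alpha$ and $A_{>i}$. The vectors $B_{<i}$ and $A_{>i}$ are conditionally independent. Hence $F_{\alpha\beta}=g_\alpha f_\beta$ for some nonnegative functions $f_0,f_1,g_0,g_1$ of $Z_i$, and therefore
\begin{equation}\label{eq:rank}
F_{11}\ge\min\{g_0,g_1\}\min\{f_0,f_1\}\ge F_{00}-|F_{10}-F_{00}|-|F_{01}-F_{00}| .
\end{equation}
For $(\alpha,\beta)\ne(1,1)$ we have
\[
\mu(z,\alpha,\beta):=\mu(Z_i=z,A_i=\alpha,B_i=\beta)=\tfrac13\,\nu(Z_i=z)F_{\alpha\beta}(z).
\]
Under $\nu$, the bit $A_i$ is uniform given $Z_i=z$ and $B_i=0$. So (E4) yields
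\[
\E_\nu|F_{10}-F_{00}|=3\sum_z|\mu(z,1,0)-\mu(z,0,0)|\le3\sqrt{2\delta_i}.
\]
In the same way, $\E_\nu|F_{01}-F_{00}|\le3\sqrt{2\delta_i'}$. Taking expectations in \eqref{eq:rank}, we obtain $\langle fg\rangle_{\bt'}\ge1-6\sqrt{\delta_i+\delta_i'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:table}]
Let $N(\bs)$ be the number of stems with pattern $\bs=(s_1,s_2,s_3)$. A dot in place of a state means summation over that state. We show that each of three properties holds with $P^*$-probability $1-O(\eps)$, and then derive \eqref{eq:good} from them. Since $P^*\le\e^\Lambda P$ and $\e^{-k\Lambda}\le n^{-k}\le\eps$, it is enough for a property to fail with $P$-probability $O(\e^{-(k+1)\Lambda})$.

(i) \emph{$N(0,\cdot,\cdot)\ge D/5$.}

By \eqref{eq:L}, $|x_v-d|\le2\sqrt{dL}\le2\eps d$ for all $v$. So under $P$ the vertex $u_1$ lies in at least $(\frac12-\eps)D$ blue edges, of which $O(D/n)$ contain $u_2$ or $u_3$. Each is hidden independently with probability at most $1/2$. By Chernoff's bound, (i) fails with $P$-probability $\e^{-\Omega(D)}$. This is small enough, as $D\ge\Lambda/\eps^2$.

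(ii) \emph{If $N(s_1,s_2,\cdot)\ge D/200$, then $N(s_1,s_2,s_3)\ge\frac12q_{s_3}N(s_1,s_2,\cdot)$ for every state $s_3$.}

The number $N(s_1,s_2,\cdot)$ is determined by $W$. Under $Q$, given $W$, the variable $N(\bs)$ has law $\Bi(N(s_1,s_2,\cdot),q_{s_3})$, and in the relevant cases its mean is at least $h/200$. So (ii) fails with conditional probability at most $64\e^{-h/1600}\le\e^{-h/2000}$. By (E5) and \eqref{eq:u3}, it fails with $P^*$-probability $O(\Lambda/h)=O(\eps^2)$.

(iii) \emph{Let $\bs'$ be $\bs$ with coordinates $i$ and $j$ interchanged. If $N(\bs)\ge h/400$ and $\max\{N(\bs),b(u_i,u_j)\}\ge d/800$, then $N(\bs')=(1+O(\eps))N(\bs)$.}

We may assume $s_i\ne s_j$. Work under $P$ and trade $u_i$ and $u_j$. This fixes $b=b(u_i,u_j)$ and $T:=N(\bs)+N(\bs')$, and we may assume $T>0$. By \eqref{eq:trade}, the mixed pairs whose red edge contains $u_i$ form a uniformly random set of $(b+x_{u_i}-x_{u_j})/2$ mixed pairs. The other pairs are oriented independently and uniformly. If $s_i$ and $s_j$ have the same color, then $N(\bs)$ has law $\Bi(T,1/2)$. Otherwise $b\ge T$, and $N(\bs)$ is hypergeometric with $T$ trials and mean $\frac T2\bigl(1\pm(x_{u_i}-x_{u_j})/b\bigr)$. In both cases \eqref{eq:hoef} shows that, except with probability $2\e^{-(k+1)\Lambda}$,
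\[
\frac{|N(\bs)-N(\bs')|}T\le\sqrt{\frac{2(k+1)\Lambda}T}+\frac{4\eps d}{\max\{T,b\}} .
\]
Under the hypotheses of (iii) the right-hand side is $O(\eps)$. There are $O(1)$ choices of $\bs,i,j$, so (iii) holds with the required probability.

Now assume (i)--(iii). By (i), some state $s$ has $N(0,s,\cdot)\ge D/20$. By (ii) and $q_0\ge1/4$, we have $N(0,s,0)\ge D/160$. By (iii), $N(0,0,s)\ge D/200$. Applying (ii) again, we get $N(0,0,s_3)\ge q_{s_3}D/400$ for every $s_3$. In particular,
\[
t_{3c}=N(0,0,\bar c)\ge h/400\quad(c=0,1),\qquad N(0,0,1)\ge d/800 .
\]
The last inequality shows that $b(u_1,u_3)$ and $b(u_2,u_3)$ are at least $d/800$. So (iii) applies to the pattern $(0,0,\bar c)$, and both $t_{1c}=N(\bar c,0,0)$ and $t_{2c}=N(0,\bar c,0)$ are $(1+O(\eps))t_{3c}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Let $H=\hh^{(k)}(n,\x)$ and $\Delta:=\log^2n$. Use the coupling of Section~\ref{sec:embed} with one round, $\alpha_1=1$ and $\beta_1=\beta:=1/\log n$. The set $F$ of edges left hidden contains $H$, and each $e\in F$ has $\xi_e\le\theta_{1,e}+\beta$. So it suffices to show that a.a.s.\ $\theta_{1,e}\le\beta$ for all $e$.

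Fix $e$. We use the switching of \cite{DFRS2}. A \emph{switching} is a $k\times k$ array of distinct vertices whose first row is $e$ in increasing order, whose rows belong to $H$, and whose columns belong to $F\setminus H$. Replacing the rows by the columns gives another subgraph of $F$ with degrees $\x$. Each such subgraph is the result of at most $(k!\Delta)^k$ switchings, since every column passes through a prescribed vertex. Let $\bc$ be the event that $e\in H$ and there are fewer than $\sqrt n$ switchings. Given $F$, the $k$-graph $H$ is uniform among the subgraphs of $F$ with degrees $\x$. Double counting therefore gives
\[
\Prob(e\in H\mid F)\le(k!\Delta)^k/\sqrt n+\Prob(\bc\mid F).
\]
Since $F$ determines $\fc_{1,e}$, it follows that $\theta_{1,e}\le\beta/2+\Prob(\bc\mid\fc_{1,e})$.

Now fix $H$ containing $e$. As $H$ has at least $n/k$ edges, we can greedily choose $\Omega(n/\Delta^2)$ of them, starting with $e$, so that no edge of $H$ meets two of the chosen ones. Group the chosen edges other than $e$ into $(k-1)$-tuples, discarding any remainder, and form one array from $e$ and each tuple. The columns of all these arrays are distinct and lie outside $H$. So each array is a switching with probability $\beta^k$, independently of the others. By Chernoff's bound, $\Prob(\bc)\le\e^{-\sqrt n}$. Markov's inequality and a union bound over $e$ complete the proof.
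\end{proof}

\section{Concluding Remarks}

\begin{remark}\label{rem:opt}
The order of $w$ in Theorem~\ref{thm:main} is forced by the degrees of the binomial model (compare \cite{KRRS,BIM}). Let $\log n\le d\le D/2$ and $w_0:=c\sqrt{d\log n}$, where $c=c(k)>0$ is small. Fix a set $R$ of $\lfloor\sqrt n\rfloor$ vertices. In $\G((d-w_0)/D)$, write the degree of $v\in R$ as $X_v+Y_v$, where $X_v$ counts the edges meeting $R$ in $v$ only. The $X_v$ are independent binomial variables with variance of order $d$. By Stirling's formula,
\[
\Prob(X_v\ge\E X_v+2w_0)\ge\exp\bigl(-O(w_0^2/d)\bigr)\ge n^{-1/4},
\]
so a.a.s.\ this event occurs for some $v\in R$. The variables $Y_v$ are independent of $(X_u)_{u\in R}$ and have variance $O(d/\sqrt n)$. Hence a.a.s.\ the first such $v$ has $|Y_v-\E Y_v|<w_0$, and so has degree above $d$. In the same way, $\G((d+w_0)/D)$ a.a.s.\ has a vertex of degree below $d$. Thus, for $r=0$ and with $w_0$ in place of $w$, each inclusion fails a.a.s.\ under every coupling.

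The term $r$ is needed too. Looking at vertices of smallest and largest degree in $\dd$ shows that the expected degrees of the two binomial $k$-graphs must differ by at least $r-O(1)$.
\end{remark}

\begin{remark}
Behague, Il'kovi\v c and Montgomery \cite{BIM} conjecture, for $k=2$, that $\Hnd$ can be placed between the last $\G_m$ of maximum degree at most $d$ and the first $\G_m$ of minimum degree at least $d$. In the range of Corollary~\ref{cor:m}, Remark~\ref{rem:opt} shows that both of these times are at distance $\Omega(n\sqrt{d\log n})$ from $M$. So Corollary~\ref{cor:m} gives the conjectured statement with the window enlarged by a constant factor. We do not prove the hitting time statement itself, and we do not determine the best constant $C$.
\end{remark}

\begin{remark}
Two regular $k$-graphs can be coupled with the same labels, independently given the labels. Therefore, with $C$ as in Theorem~\ref{thm:main}, if $C^2\log n\le d\le d'\le D/2$ and $d'-d\ge2C\sqrt{d'\log n}$, then one can have
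\[
\hh^{(k)}(n,d)\subset\hh^{(k)}(n,d')\qquad\text{a.a.s.}
\]
For graphs this is a case of a monotonicity conjecture from \cite{GIM1}. The sandwich theorem of \cite{BIM} gives it when $d/\log n\to\infty$ and $d'-d$ is at least a constant fraction of $d$.
\end{remark}

\begin{remark}
For $d=o(\log n)$ the upper inclusion is still meaningful. Gao, Isaev and P\'erez-Gim\'enez \cite{GIP} embed a random regular graph of such degree into a binomial graph with expected degree $O(\log n)$. We expect the same for all $k$. Our argument does not reach this range, because Lemma~\ref{lem:move} needs a large multiple of $\log n$ hidden red edges at each vertex.
\end{remark}

\end{document}
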